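\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\gtwo}{\ensuremath{\mathrm{G}_2}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\hnu}{\widehat{d\nu}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Lie}{\mathcal{L}}

\begin{document}

\title[Nearly K\"ahler $6$-manifolds with large Betti numbers]{Nearly K\"ahler $6$-manifolds with arbitrarily large Betti numbers from toric \gtwo{} cones}
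\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many diffeomorphism types of closed simply connected nearly K\"ahler $6$-manifolds, and hence infinitely many topological types of cones with holonomy \gtwo{} and an isolated singularity. The simply connected examples in the literature are carried by only four manifolds.

More precisely, we prove that a closed simply connected $6$-manifold has a nearly K\"ahler structure with three-torus symmetry if and only if it is a connected sum of $m$ copies of $S^2\times S^4$ and $m+1$ copies of $S^3\times S^3$ for some $m\geq 0$. For each $m\geq1$ there are infinitely many such structures.

The construction starts from the cone over $S^3\times S^3$ and inserts new loci fixed by short circles in the torus, much as one adds centres to a Gibbons--Hawking metric. It is carried out on the orbit space, where we reduce the problem to a determined elliptic system with prescribed poles.
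\end{abstract}

\maketitle

\section{Introduction}

Cones with holonomy \gtwo{} are the local models for isolated singularities of \gtwo-manifolds, and the models at infinity for asymptotically conical ones. The cross-section of such a cone is a nearly K\"ahler $6$-manifold. There is no counterpart of the Calabi conjecture that produces these manifolds, and the list of examples has remained very short. In this paper we give an analytic construction of closed simply connected nearly K\"ahler $6$-manifolds, and use it to show that their Betti numbers are unbounded.

\subsubsection*{The known nearly K\"ahler manifolds}
The homogeneous examples are $S^6$, $S^3\times S^3$, $\C P^3$ and the flag manifold $\SU(3)/T^2$ \cite{WG,But}. Foscolo and Haskins \cite{FH} found one further structure on $S^6$ and one on $S^3\times S^3$, both of cohomogeneity one. There are also many free quotients of $S^3\times S^3$ \cite{CV}. As far as we know these six structures are the only simply connected examples in the literature; see also \cite[Part 3]{FHN2}. None has $b_2>2$ or $b_3>2$. One dimension lower the picture is quite different: Sasaki--Einstein $5$-manifolds, the cross-sections of Calabi--Yau cones, occur with every value of $b_2$ \cite{BG,FOW}.

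\subsubsection*{Circle symmetry and collapse}
Foscolo, Haskins and Nordstr\"om \cite{FHN} use the abundance of Calabi--Yau cones to construct complete \gtwo-metrics on circle bundles with short fibres. Their circle acts freely. They propose as a next step to allow fixed points, which appear on the quotient as Dirac-type singularities along special Lagrangian submanifolds.

We apply this idea to cones. A cone has no length scale against which the fibres could be shrunk, but dividing by a large cyclic subgroup of the circle has the same effect. Once the circle is short, a new fixed locus is a small perturbation of the data on the quotient, although it changes the topology of the total space.

\subsubsection*{Three-torus symmetry}
To make this precise we work with an action of a $3$-torus. Madsen and Swann \cite{MS} showed that a \gtwo-metric with such a symmetry is described by a positive $3\times3$ matrix $V$ on an open subset of $\R^4$, with poles along a graph. For a cone the graph is a union of rays. Nearly K\"ahler manifolds with three-torus symmetry were studied by Moroianu and Nagy \cite{MN} and by Dixon \cite{Dix1,Dix2}. The only closed simply connected example known to them was the homogeneous $S^3\times S^3$, which has four rays. Our main theorem says that any finite set of further rays can be added.

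\begin{theorem}\label{thm:main}
Let $u_1,\dots,u_4$ be vectors that span $\R^3$ and have sum zero. Let $n\geq5$ and let $w_1,\dots,w_n\in\R^3$ have sum zero. Assume that $u_1,\dots,u_4,w_5,\dots,w_n$ are non-zero and generate distinct rays. Set
\[
v_p=u_p+\epsilon w_p\quad(p\leq4),\qquad v_p=\epsilon w_p\quad(p\geq5).
\]
Then there exist $\epsilon_0,C>0$ with the following property. Suppose that $0<\epsilon<\epsilon_0$ and that every $v_p$ is a primitive element of a lattice $\Lambda\subset\R^3$. Then there is a closed nearly K\"ahler $6$-manifold $M$ with an effective action of $T=\R^3/\Lambda$ by automorphisms, such that:
\begin{enumerate}
\item $M/T$ is homeomorphic to $S^3$, and the action is free except on $n$ orbits, whose isotropy groups are the circles $\R v_p/\Z v_p$;
\item $\pi_1(M)\cong\Lambda/(\Z v_1+\dots+\Z v_n)$;
\item $\Vol(M)\leq C\covol(\Lambda)$.
\end{enumerate}
\end{theorem}

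\subsubsection*{Consequences of the main theorem}
The lattice condition is easy to satisfy for every $n$. We can therefore say exactly which simply connected manifolds occur. For $m\geq0$ put
\[
X_m=\#_m(S^2\times S^4)\;\#\;\#_{m+1}(S^3\times S^3).
\]

\begin{theorem}\label{thm:types}
A closed simply connected $6$-manifold admits a nearly K\"ahler structure invariant under an effective action of a $3$-torus if and only if it is diffeomorphic to some $X_m$. For every $m\geq1$, the manifold $X_m$ carries a sequence of such structures whose volumes tend to zero. In particular it carries infinitely many that are pairwise non-isometric.
\end{theorem}

The cones over all these manifolds have holonomy exactly \gtwo. So there are \gtwo{} cones whose cross-sections are simply connected, have arbitrarily large $b_2$ and $b_3$, and have arbitrarily small volume. The ``only if'' part of Theorem \ref{thm:types} is elementary and is close to results of Dixon \cite{Dix2} and McGavran \cite{McG}. The new content is the existence statement.

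\subsubsection*{A determined elliptic system}
The Madsen--Swann equations are overdetermined: they consist of a second-order equation together with the constraint that $V$ is divergence-free. We extend the second-order equation to all symmetric matrices in such a way that each component of the divergence of a solution satisfies a \emph{scalar} elliptic equation. For a homogeneous solution, that component can only be a multiple of a Green's function with pole at the vertex. The multiple vanishes because $\sum v_p=0$. Enlarging a system and then showing that the extra terms vanish is a standard device, which is also used in \cite{FHN}.

\subsubsection*{Solving the system}
The pole of $V$ along a ray has rank one, and this makes the nonlinear terms less singular than the linear ones. We can therefore work in fixed weighted spaces on a punctured $3$-sphere, in which the equation depends smoothly on $\epsilon$ up to $\epsilon=0$. No gluing at the scale of the short circles is needed. The linearisation at $\epsilon=0$ has index zero, and it is injective because $S^3\times S^3$ is infinitesimally rigid, by a theorem of Moroianu and Semmelmann \cite{MSem}. The lattice enters only at the end, when we build the total space.

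\subsubsection*{Further extensions}
Theorem \ref{thm:main} only reaches configurations in which four of the vectors are much longer than the others. It is natural to ask whether every spanning collection of primitive vectors with distinct rays and sum zero occurs, in analogy with Minkowski's theorem on polytopes. One can also hope to replace the rays by trivalent graphs and obtain asymptotically conical \gtwo-manifolds. We prove neither statement here.

\subsubsection*{Connections to physics}
In M theory, a codimension-four fixed locus of a circle action is a D6-brane, and cones over $S^3\times S^3$ and its quotients were studied from this point of view by Atiyah and Witten \cite{AW}. In this language we add a fixed number of branes to a background with large flux. The interpretation is not used in the proofs.

\subsection*{Organisation}
Section \ref{sec:prelim} collects two facts about cones. Section \ref{sec:toric} recalls the toric ansatz and derives the determined system. Section \ref{sec:poles} introduces solutions with poles along rays and shows that they give smooth nearly K\"ahler manifolds. Section \ref{sec:lin} proves that the linearisation at the cone over $S^3\times S^3$ is invertible. Theorem \ref{thm:main} is proved in Section \ref{sec:exist} and Theorem \ref{thm:types} in Section \ref{sec:examples}. Appendix \ref{app} contains the weighted analysis.

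\section{Preliminaries on nearly K\"ahler manifolds and \gtwo{} cones}\label{sec:prelim}

A \emph{nearly K\"ahler structure} on a $6$-manifold $M$ is an $\SU(3)$-structure $(\omega,\Omega)$ with $d\omega=3\Real\Omega$ and $d\Imag\Omega=-2\omega^2$. Its metric satisfies $\operatorname{Ric}=5g_M$. The equations say that
\[
\varphi=t^2dt\wedge\omega+t^3\Real\Omega
\]
is a torsion-free \gtwo-structure on the cone $C(M)=(\R_+\times M,\,dt^2+t^2g_M)$. Conversely, every torsion-free \gtwo-structure that induces a cone metric has this form. If $M$ is closed, simply connected and not the round sphere, the holonomy of $C(M)$ is exactly \gtwo{} \cite{Bar}.

\subsection{Recognising cones}
Our metrics will come with a homothetic vector field that is not obviously a gradient. The following form of a theorem of Gauduchon deals with this.

\begin{prop}\label{prop:cone}
Let $(\hat M,g)$ be a connected Ricci-flat $7$-manifold with a proper cocompact action of $\R_+$, such that $s\in\R_+$ multiplies $g$ by $s^2$. Then $g=dt^2+t^2g_M$ for a function $t>0$, and $M=\{t=1\}$ is closed and meets each orbit once. The function $t$ is invariant under any torus of isometries that commutes with the action.
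\end{prop}

\begin{proof}
The Levi-Civita connection descends to a closed, non-exact Einstein--Weyl structure on the compact quotient of $\hat M$ by $2^{\Z}$. By \cite{Gau}, the conformal class contains a metric with coclosed Lee form, unique up to scale, and for a closed Einstein--Weyl structure this Lee form is parallel. Scale the metric so that the Lee form has length one, and write its lift as $t^{-2}g$. This lift is complete and $d\log t$ is parallel, so it splits as $(d\log t)^2+g_M$. By uniqueness it is invariant under $\R_+$ and under the torus. Hence $s$ multiplies $t$ by $s$, and the torus preserves $t$.
\end{proof}

\subsection{Infinitesimal rigidity}
Let $M_0=\SU(2)^3/\Delta\SU(2)\cong S^3\times S^3$ carry its homogeneous nearly K\"ahler structure. Its Killing fields preserve this structure. Moroianu and Semmelmann \cite{MSem}, building on \cite{MNS}, proved that $M_0$ is infinitesimally rigid: every smooth solution of the linearised nearly K\"ahler equations on $M_0$ is the Lie derivative of $(\omega,\Omega)$ along a vector field. We need the corresponding statement on the cone.

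\begin{prop}\label{prop:rigid}
Let $\dot\varphi$ be a smooth solution on $C(M_0)$ of the linearisation of $d\varphi=0=d{*}\varphi$, with $\Lie_{t\partial_t}\dot\varphi=3\dot\varphi$. Then $\dot\varphi=\Lie_Y\varphi$ with $Y=Y'+(\log t)K$, where $Y'$ is dilation-invariant and $K$ is a Killing field of $M_0$.
\end{prop}

\begin{proof}
The variation of the metric solves the linearised Ricci-flat equation and has the form
\[
\dot g=2\lambda\,dt^2+t\,(dt\otimes\beta+\beta\otimes dt)+t^2\kappa
\]
for tensors $\lambda,\beta,\kappa$ on $M_0$. Subtracting a Lie derivative along $f\,t\partial_t$, with $f\in C^\infty(M_0)$, changes $\beta$ by $-df$. So we may assume that $d^*\beta=0$.

To first order, the second fundamental form of $\{t=1\}$ is $(1-\lambda)$ times the induced metric minus $\frac12\Lie_\beta g_{M_0}$. The contracted Codazzi equation therefore gives
\[
5\,d\lambda=\tfrac12\operatorname{div}(\Lie_\beta g_{M_0}).
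\]
Pairing with $\beta$ and integrating shows that $\beta$ is a Killing field, and then $\lambda$ is constant. After subtracting the Lie derivative along $\lambda t\partial_t+(\log t)\beta$, which is again homogeneous, we have $\lambda=0$ and $\beta=0$. Then $\dot\varphi$ is induced by a first-order deformation of the $\SU(3)$-structure on $M_0$. This deformation solves the linearised nearly K\"ahler equations, so it is a Lie derivative.
\end{proof}

\section{$T^3$-invariant torsion-free \gtwo-structures}\label{sec:toric}

In this section we recall the ansatz of Madsen and Swann, with enough detail to fix signs, and then derive the elliptic system that we shall solve.

We use coordinates $(\nu,\mu)$ on $\R^4=\R^3\times\R$ and write $\partial_i=\partial/\partial\nu^i$. The indices $h,i,j,k,l$ run from $1$ to $3$, and repeated indices are summed. For an $\R^3$-valued $1$-form $\alpha$ we write $\hat\alpha_i=\frac12\varepsilon_{ijk}\alpha^j\wedge\alpha^k$ and $\alpha^{123}=\alpha^1\wedge\alpha^2\wedge\alpha^3$.

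\subsection{A Gibbons--Hawking-type ansatz}
Let $T=\R^3/\Lambda$, let $\theta$ be a connection on a principal $T$-bundle over an open subset of $\R^4$, and let $V$ be a positive definite symmetric matrix function on that subset. Write $V=\Sigma\Sigma^{\top}$ with $\det\Sigma>0$, and define a coframe by
\begin{equation}\label{eq:coframe}
e=\Sigma^{-1}\theta,\qquad f=(\det\Sigma)\,\Sigma^{-1}d\nu,\qquad f^0=(\det\Sigma)\,d\mu .
\end{equation}
The form $\varphi=\hat e_i\wedge f^i-f^{123}+f^0\wedge e^i\wedge f^i$ is a \gtwo-structure for which this coframe is orthonormal. With $A=(\det V)V^{-1}$ we have
\begin{equation}\label{eq:phi}
\begin{aligned}
\varphi&=\hat\theta_i\wedge d\nu^i+A_{ij}\,d\mu\wedge\theta^i\wedge d\nu^j-\det V\,d\nu^{123},\\
{*}\varphi&=d\mu\wedge\theta^{123}-V^{ij}\,\hat\theta_i\wedge\hnu_j-\det V\,d\mu\wedge\theta^i\wedge\hnu_i .
\end{aligned}
\end{equation}
If $\xi_1,\xi_2,\xi_3$ generate the action, then
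\begin{equation}\label{eq:moment}
d\nu^i=\tfrac12\varepsilon^{ijk}\varphi(\xi_j,\xi_k,\cdot),\quad
d\mu=-{*}\varphi(\xi_1,\xi_2,\xi_3,\cdot),\quad
(V^{-1})_{ij}=g(\xi_i,\xi_j).
\end{equation}
Conversely, suppose that $T$ acts freely, preserving a \gtwo-structure that vanishes on the orbits, and that $\nu,\mu,V$ satisfy \eqref{eq:moment}. Then $(\nu,\mu)$ are local coordinates on the quotient and $\varphi$ has the form \eqref{eq:phi}, because \gtwo{} acts transitively on orthonormal triples on which $\varphi$ vanishes.

For any symmetric matrix function $V$ define
\begin{equation}\label{eq:F}
D^i=\partial_jV^{ij},\qquad
F^i=-\partial_\mu V^{ij}\,\hnu_j-\varepsilon_{jkl}V^{lh}\partial_hV^{ik}\,d\nu^j\wedge d\mu .
\end{equation}

\begin{prop}[Madsen--Swann \cite{MS}]\label{prop:MS}
The structure \eqref{eq:phi} is torsion-free if and only if $D=0$ and $d\theta=F$. Moreover $d\varphi$ and $d{*}\varphi$ are linear in the pair $(D,\,d\theta-F)$, with coefficients depending smoothly on $V$ and $\theta$.
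\end{prop}

\begin{proof}
Write $d\theta^i=P^{ij}\hnu_j+R^i_j\,d\nu^j\wedge d\mu$, and sort the terms of $d\varphi$ and $d{*}\varphi$ by their degree in $\theta$. The terms of degree two in $d{*}\varphi$ vanish exactly when $D=0$ and $P=-\partial_\mu V$. Given this, the term of degree zero in $d\varphi$ vanishes, and the terms of degree one vanish exactly when $R^i_j=-\varepsilon^{ikl}\partial_kA_{lj}$. The remaining terms of $d{*}\varphi$ are multiples of $\varepsilon_{ijk}V^{il}R^j_l+\partial_k\det V$, which for this value of $R$ equals $-A_{kl}D^l$. Finally,
\[
\varepsilon^{ikl}\partial_kA_{lj}=\varepsilon_{jkl}\bigl(V^{lh}\partial_hV^{ik}+V^{ik}D^l\bigr).\qedhere
\]
\end{proof}

\subsection{A determined elliptic system}
For a function $u$ put
\[
\cA u=\partial_\mu^2u+\partial_i(V^{ij}\partial_ju),\qquad
J(u)=\partial_\mu u\,d\nu^{123}-V^{ij}\partial_ju\,d\mu\wedge\hnu_i .
\]
Then $dJ(u)=(\cA u)\,d\mu\wedge d\nu^{123}$. The system that we shall solve is $E(V)=0$, where
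\begin{equation}\label{eq:E}
E^{ij}=\cA V^{ij}-\partial_lV^{ik}\,\partial_kV^{jl}.
\end{equation}
Where $V>0$ this is a quasilinear elliptic system with scalar principal symbol.

\begin{lemma}\label{lem:identity}
For every symmetric matrix function $V$,
\[
dF^i=-J(D^i)-E^{ij}\,d\mu\wedge\hnu_j .
\]
\end{lemma}

\begin{proof}
The coefficient of $d\nu^{123}$ in $-dF^i$ is $\partial_\mu D^i$. The coefficient of $d\mu\wedge\hnu_j$ is
\[
\partial_\mu^2V^{ij}+\partial_l(V^{lh}\partial_hV^{ij})-\partial_k(V^{jh}\partial_hV^{ik})=E^{ij}-V^{jh}\partial_hD^i .\qedhere
\]
\end{proof}

Thus a torsion-free structure has $E=0$, and conversely $E=0$ and $D=0$ imply that $F$ is closed. All these expressions are equivariant under $\SL(3,\R)$, acting by $\nu\mapsto g\nu$ and $V\mapsto gVg^{\top}$.

\section{Homogeneous solutions with poles along rays}\label{sec:poles}

We now specify the behaviour of $V$ under dilations and along its poles. We then show that a positive solution of $E(V)=0$ with this behaviour gives a smooth nearly K\"ahler manifold.

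Let $\R_+$ act on $\R^4$ by $(\nu,\mu)\mapsto(s^3\nu,s^4\mu)$, with generator $Z=3\nu^i\partial_i+4\mu\partial_\mu$. A function or form has \emph{weight} $w$ if the action multiplies it by $s^w$. If $V$ has weight $-2$, then $D$ has weight $-5$, $E$ has weight $-10$, and $F$ is invariant.

\subsection{Admissible matrices}
Fix $g_1,\dots,g_n\in\SL(3,\R)$ such that the rays $\ell_p=\{(s\,g_p\mathbf e_3,0):s>0\}$ are distinct, and fix real numbers $q_p$. We call $v_p=q_p\,g_p\mathbf e_3$ the \emph{charge} of $\ell_p$; it may be zero. Let $B\subset\R^4$ be the complement of the rays and the origin. It is simply connected.

Near $\ell_p$ we always apply $g_p^{-1}$, so that the ray becomes the positive $\nu^3$-axis. We then write
\[
z=\nu^3,\qquad x=(\nu^1,\nu^2,\mu),\qquad r=|x|,
\]
and let the indices $a,b,c$ run from $1$ to $2$. Choose a positive function $\tau$ of weight one that equals $z^{1/3}$ near each ray. The set $\Sph=\{\tau=1\}$ is a $3$-sphere with $n$ marked points, and a homogeneous function is determined by its restriction to $\Sph$.

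For a homogeneous function, $u=O(r^s)$ means that its restriction to $\{z=1\}$ lies in the weighted H\"older space $C^{l,\alpha}_s$ of Appendix \ref{app}. We take $l=4$ for the entries of $V$, and $l$ drops by one with each derivative. An $x$-derivative lowers the order $s$ by one. By Euler's relation, \emph{$\partial_z$ does not lower the order}. We fix $\delta=\frac1{20}$.

\begin{definition}\label{def:adm}
A symmetric matrix function $V$ on $B$ of weight $-2$ and class $C^{4,\alpha}_{\rm loc}$ is \emph{admissible} if near each $\ell_p$
\[
V^{ab}=G^{ab}+O(r^{1-2\delta}),\qquad V^{a3}=O(r^{-\delta}),\qquad V^{33}=H+O(r^{-3\delta}).
\]
Here $G=z^{-2/3}G_p$ for a constant positive definite $2\times2$ matrix $G_p$, and
\[
H=\frac{q_p}{4\pi\sqrt{\det G}\,|y|},\qquad y=\bigl(G^{-1/2}(\nu^1,\nu^2),\,\mu\bigr)\in\R^3 .
\]
\end{definition}

The function $H$ is annihilated by $\Delta_G=\partial_\mu^2+G^{ab}\partial_a\partial_b$, which is the flat Laplacian in $y$ at fixed $z$. With fixed cut-off functions $\chi_p$ of weight zero, we write
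\[
V=\sum_p\chi_p\,(G\oplus H)+U .
\]
The remainder $U$ ranges over a Banach space $\cX$. It consists of $C^{4,\alpha}$ matrices of weight $-2$ whose $ab$, $a3$ and $33$ entries have orders
\[
1-2\delta,\qquad -\delta,\qquad -3\delta .
\]
Let $\cY$ be the space of $C^{2,\alpha}$ matrices of weight $-10$ with orders
\[
-1-2\delta,\qquad -2-\delta,\qquad -2-3\delta .
\]

\begin{lemma}\label{lem:orders}
Let $V$ be admissible. Near each ray the following hold.
\begin{enumerate}
\item If $u=O(r^s)$, then $\cA u-\Delta_Gu=O(r^{s-1-2\delta})$.
\item $E(V)=\Delta_GU+N$, where $N^{ab}=O(r^{-1-\delta})$, $N^{a3}=O(r^{-2})$ and $N^{33}=O(r^{-2-2\delta})$.
\item $D=O(r^{-1-\delta})$. If $\sigma$ is the solid angle form of $y$, then
\[
F^3=\frac{q_p}{4\pi}\,\sigma+O(r^{-1-3\delta}),\qquad
F^a=O(r^{-1-3\delta})\,dx\wedge dx+O(r^{-3\delta})\,dx\wedge dz .
\]
\end{enumerate}
In particular the flux of $F$ through a small sphere around $\ell_p$ tends to $v_p$ as the sphere shrinks. The map $(q,G_1,\dots,G_n,U)\mapsto E(V)\in\cY$ is smooth, and the error terms in {\rm(2)} and {\rm(3)} satisfy the same estimates after differentiation in these variables.
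\end{lemma}

\begin{proof}
Part (1) follows from
\[
\cA u-\Delta_Gu=\partial_a\bigl((V^{ab}-G^{ab})\partial_bu\bigr)+\partial_a(V^{a3}\partial_zu)+\partial_z(V^{a3}\partial_au)+\partial_z(V^{33}\partial_zu).
\]
For $u=V^{33}$, $V^{a3}$ and $V^{ab}-G^{ab}$ this expression has order $-2-2\delta$, $-1-3\delta$ and $-4\delta$ respectively. For $u=G^{ab}$ only the second and fourth terms survive, and the order is $-1-\delta$.

Next consider $Q^{ij}=\partial_lV^{ik}\partial_kV^{jl}$. We have $\partial_cV^{ab}=O(r^{-2\delta})$ and $\partial_zV^{ab}=O(1)$. Hence
\begin{align*}
Q^{33}&=\partial_bV^{a3}\partial_aV^{b3}+2\,\partial_aV^{33}\partial_zV^{a3}+(\partial_zV^{33})^2=O(r^{-2-2\delta}),\\
Q^{a3}&=\partial_zV^{ac}\,\partial_cV^{33}+O(r^{-1-3\delta})=O(r^{-2}),\\
Q^{ab}&=\partial_zV^{ac}\,\partial_cV^{b3}+\partial_cV^{a3}\,\partial_zV^{bc}+O(r^{-4\delta})=O(r^{-1-\delta}).
\end{align*}
Since $\Delta_G$ annihilates $G$ and $H$, this proves (2).

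Part (3) is read off from \eqref{eq:F}. The only terms of order $-2$ are
\[
-\partial_\mu H\,d\nu^1\wedge d\nu^2-\varepsilon_{a3b}G^{bc}\partial_cH\,d\nu^a\wedge d\mu
\]
in $F^3$. They equal $q_p\sigma/4\pi$ up to terms of order $-1$ that contain $dz$. The $dx\wedge dz$ terms of $F^a$ involve only $\partial_\mu V^{ab}$ and $V^{ch}\partial_hV^{ab}$, both of order $-2\delta$.

All the expressions are polynomial in $G,H,U$ and their derivatives, and $H=O(r^{-1})$ depends smoothly on $(q_p,G_p)$. This gives the last assertion.
\end{proof}

The term $N$ is smaller by a factor $r^\delta$ than a general element of $\cY$. This is the reason for the three different exponents in Definition \ref{def:adm}.

\subsection{Vanishing of the divergence}

\begin{lemma}\label{lem:div}
Let $V$ be admissible and positive definite on $B$. Let $u$ have weight $-5$ and be $O(r^{-1-\delta})$ near each ray. Suppose that $J(u)=d\Phi$ for a dilation-invariant $2$-form $\Phi$, and that the fluxes of $\Phi$ through small spheres around the rays have limits with sum zero. Then $u=0$.
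\end{lemma}

\begin{proof}
We first improve the bound near the rays. Since $J(u)$ is closed, $\cA u=0$, so $\Delta_Gu=O(r^{-2-3\delta})$ by Lemma \ref{lem:orders}. By Lemma \ref{lem:newton}, on the slice $z=1$ we have
\[
u=\frac{c}{|y|}+O(r^{-3\delta})
\]
for a constant $c$. The integral of $Z\lrcorner J(u)$ over a small sphere in this slice then tends to a non-zero multiple of $c$. But $Z\lrcorner J(u)=-d(Z\lrcorner\Phi)$ is exact, so $c=0$. Thus $u=O(r^{-3\delta})$ and $J(u)=O(r^{-1-4\delta})$. In particular $J(u)$ is integrable on $\Sph$, and small tubes around the rays contribute nothing to Stokes' theorem.

Put $|du|^2=(\partial_\mu u)^2+V^{ij}\partial_iu\,\partial_ju$. Let $\phi$ be a bounded increasing smooth function. We integrate $d(\phi(u)J(u))$ over a shell and use the invariance of $J(u)$ to get
\begin{equation}\label{eq:shell}
\int_{s_0\leq\tau\leq s_1}\phi'(u)\,|du|^2\,d\mu\wedge d\nu^{123}
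=\int_{\Sph}\bigl(\phi(s_1^{-5}u)-\phi(s_0^{-5}u)\bigr)J(u).
\end{equation}

Take $s_0=1$, $s_1=2$ and $\phi(u)=\tanh(u/\lambda)$, and let $\lambda\to0$. The right-hand side tends to zero by dominated convergence. If $u$ had a zero at which $du\neq0$, the left-hand side would be bounded away from zero. So there is no such zero. By Hopf's boundary lemma and the connectedness of $B$, either $u\equiv0$ or $u$ has no zeros.

Suppose that $u$ has no zeros. Take $\phi=\tanh$ and let $s_0\to0$ and $s_1\to\infty$. The right-hand side of \eqref{eq:shell} tends to $\pm\int_{\Sph}d\Phi$, which vanishes by the assumption on the fluxes. Then $du=0$, which is impossible for a non-zero function of weight $-5$.
\end{proof}

\subsection{From homogeneous solutions to nearly K\"ahler manifolds}

\begin{prop}\label{prop:build}
Let $V$ be an admissible positive definite solution of $E(V)=0$, with all $q_p>0$ and $\sum v_p=0$. Suppose that each $v_p$ is a primitive element of a lattice $\Lambda$. Then there is a closed nearly K\"ahler manifold $M$ with properties {\rm(1)} and {\rm(2)} of Theorem \ref{thm:main}, such that the free part of $C(M)$ is given by \eqref{eq:phi}.
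\end{prop}

\begin{proof}
\emph{The free part.} By elliptic regularity $V$ is smooth on $B$. By Lemma \ref{lem:identity}, $J(D^i)=-dF^i$. Lemmas \ref{lem:orders} and \ref{lem:div} then give $D=0$, and so $dF=0$. The group $H_2(B;\Z)$ is generated by spheres linking the rays, on which $F$ has periods $v_p\in\Lambda$. Hence $F$ is the curvature of a connection $\theta$ on a principal $T$-bundle $P\to B$, and $\pi_1(P)=\Lambda/\sum\Z v_p$. By Proposition \ref{prop:MS}, the form \eqref{eq:phi} is torsion-free on $P$.

The closed form $Z\lrcorner F$ is exact, say $Z\lrcorner F^i=-d\psi^i$. The horizontal lift of $Z$ plus $\psi^i\xi_i$ preserves $\theta$. Its flow is an action of $\R_+$ on $P$ that commutes with $T$ and multiplies $\varphi$ by $s^3$.

\emph{A gauge near a ray.} We use $(y,z)$ as coordinates, with $y$ in a small punctured ball and $z$ near $1$. Consider a closed $2$-form $\Phi=\Phi'+dz\wedge\Phi''$, where $\Phi'$ and $\Phi''$ do not involve $dz$ and $\Phi'=O(r^{-1-3\delta})$. Radial integration from $y=0$ in each slice gives $\vartheta=O(r^{-3\delta})$ with $d_y\vartheta=\Phi'$. The form $\Phi''-\partial_z\vartheta$ is closed on each slice, so it equals $d_y\psi$ for a function $\psi$, and
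\[
\Phi=d(\vartheta-\psi\,dz).
\]
If $\Phi''=O(r^{-1-3\delta})$ we can take $\psi=O(r^{-3\delta})$. If $\Phi''=O(r^{-3\delta})$ we can take $\psi=O(r^{1-3\delta})$.

Apply this to $F^3-q_p\sigma/4\pi$ and to $F^a$, using Lemma \ref{lem:orders}(3). It is convenient to pass locally to the cover of $P$ with structure group $\R^3/\Z v_p=S^1\times\R^2$. The cover is identified with a region in $(\C^2\setminus0)\times\R_z\times\R^2_\phi$, where $\zeta\in\C^2$ is sent to $y$ by the Hop map. In this identification
\begin{align*}
\theta^3&=\theta_0+O(r^{-3\delta})\,dy+O(r^{-3\delta})\,dz,\\
\theta^a&=d\phi^a+O(r^{-3\delta})\,dy+O(r^{1-3\delta})\,dz,
\end{align*}
with $\theta_0$ the standard connection of period $q_p$.

\emph{The local model.} Let $\gamma=\sqrt{\det G}$ and $\mathcal V=\gamma H=q_p/4\pi|y|$. Consider the coframe
\begin{gather*}
\bar e^a=(G^{-1/2}d\phi)^a,\qquad \bar e^3=(\gamma/\mathcal V)^{1/2}\theta_0,\qquad \bar f^3=\gamma\,dz,\\
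\bar f^a=(\gamma\mathcal V)^{1/2}dy^a,\qquad \bar f^0=(\gamma\mathcal V)^{1/2}dy^3 .
\end{gather*}
It defines the \gtwo-structure
\[
\bar\varphi=\bar e^1\wedge\bar e^2\wedge\bar f^3+\gamma\,(\bar e^2\wedge\varpi_1-\bar e^1\wedge\varpi_2-\bar f^3\wedge\varpi_3),
\]
where $\varpi_i=\theta_0\wedge dy^i+\mathcal V\,\widehat{dy}_i$. The $\varpi_i$ are the Gibbons--Hawking expressions for the flat hyperk\"ahler forms on $\C^2$. So $\bar\varphi$ extends to a smooth \gtwo-structure across $\zeta=0$.

In the metric of $\bar\varphi$ we have $|dy|\sim r^{1/2}\sim|\zeta|$ and $|dz|\sim1$. Admissibility gives
\[
(G\oplus H)^{-1/2}\,V\,(G\oplus H)^{-1/2}=1+O(r^{1/2-\delta}),
\]
and $G^{-1/2}(d\nu^1,d\nu^2)=(dy^1,dy^2)+O(r)\,dz$. So for a suitable $\Sigma$, the coframe \eqref{eq:coframe} differs from the model coframe by $O(r^{1/2-3\delta})$. Therefore
\[
|\varphi-\bar\varphi|=O(|\zeta|^{1-6\delta}),\qquad |\nabla(\varphi-\bar\varphi)|=O(|\zeta|^{-6\delta}).
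\]
Since $48\delta<4$, the form $\varphi$ extends across $\zeta=0$ as a \gtwo-structure of class $W^{1,8}$.

\emph{Smoothness.} The metric is of class $W^{1,8}$ and is Ricci-flat off a submanifold of codimension four. Its Christoffel symbols are $O(|\zeta|^{-6\delta})$, so a cut-off argument shows that it is weakly Ricci-flat everywhere. A weakly Ricci-flat metric of class $W^{1,p}$, with $p$ greater than the dimension, is smooth in harmonic coordinates, and these coordinates are of class $W^{2,p}$; see \cite{DK,And}. The form $\varphi$ is parallel, so it is smooth as well.

Because $v_p$ is primitive, the deck group $\Lambda/\Z v_p$ acts on $\R^2_\phi$ as a lattice of translations. It therefore acts freely on the extension. We obtain a smooth manifold $\hat M\supset P$ with a torsion-free \gtwo-structure and a proper map to $\R^4\setminus0$. Over each point of $\ell_p$ we have added one orbit, with isotropy group $\R v_p/\Z v_p$. The actions of $T$ and $\R_+$ extend to $\hat M$ by continuity. They are smooth because they are actions by isometries and homotheties.

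\emph{Conclusion.} By Proposition \ref{prop:cone}, $\hat M=C(M)$ for a closed $T$-invariant nearly K\"ahler manifold $M\cong\hat M/\R_+$. Its orbit space is $\Sph$. Since $\hat M\setminus P$ has codimension four, $\pi_1(M)=\pi_1(P)$.
\end{proof}

\section{The linearisation at the cone over $S^3\times S^3$}\label{sec:lin}

In this section we identify the solution that we shall deform, and prove that it is non-degenerate. Fix $u_1,\dots,u_4$ as in Theorem \ref{thm:main}.

\subsection{The model solution}
The multi-moment map of $M_0$ was computed in \cite{Dix1,MN}. We need the following form of that computation.

\begin{prop}\label{prop:model}
Let $T_0$ be the maximal torus of $\SU(2)^3$ modulo the kernel of its action. For a suitable basis of its Lie algebra, $(\nu,\mu)$ identifies $C(M_0)/T_0$ with $\R^4\setminus0$. The action is free except over the four rays through the points $(u_p,0)$, and near these rays $r$ is comparable to the squared distance from the singular orbits. The resulting matrix $V_0$ is admissible, with charges $u_1,\dots,u_4$.
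\end{prop}

\begin{proof}
We begin with the standard basis of the torus. At the point $[g_1,g_2,g_3]$, identify the tangent space $\mathfrak{su}(2)^3/\Delta$ with $\R^3\otimes\C$ by $(a_j)\mapsto\sum e^{2\pi ij/3}a_j$. Up to constants, the $\SU(3)$-structure becomes the standard one. The generator $\xi_j$ becomes $e^{2\pi ij/3}\mathbf n_j$, where $\mathbf n_j\in S^2$ is the image of $g_j$ under the Hopf map. The orbit space $M_0/T_0$ is $(S^2)^3/\mathrm{SO}(3)$, and the action is free unless the three vectors $\mathbf n_j$ are parallel.

For cyclic $(i,j,k)$ put $c_i=\mathbf n_j\cdot\mathbf n_k$, and let $\eta=\det(\mathbf n_1,\mathbf n_2,\mathbf n_3)$. These four functions separate orbits. Let $\Gamma$ be the Gram matrix of the $\mathbf n_j$. The form $\varphi=\frac13d(t^3\omega)$ has an invariant primitive, so it vanishes on the orbits. Up to non-zero constant factors, which we suppress, the solution of \eqref{eq:moment} is
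\[
\nu^i=t^3c_i,\qquad \mu=t^4\eta,\qquad V_0^{-1}=t^2(3-\Gamma).
\]

Given $(\nu,\mu)\neq0$, let $Y$ be the symmetric matrix with zero diagonal and off-diagonal entries $Y_{jk}=\nu^i$. An orbit over $(\nu,\mu)$ corresponds to a number $t>0$ such that $t^3+Y\geq0$ and $t^{-1}\det(t^3+Y)=\mu^2$. The least eigenvalue of $Y$ is non-positive. So on the range where $t^3+Y\geq0$, the left-hand side increases strictly from $0$ to $\infty$, and there is exactly one such $t$. Hence $(\nu,\mu)$ is a bijection. It is a local diffeomorphism on the free part.

The singular orbits are at $c=(1,1,1)$ and at its images under even sign changes. By symmetry it suffices to treat the first. Write $s_i=1-c_i\geq0$ and $\varsigma=\sum s_i$, and let $s^\perp$ be the part of $s$ orthogonal to $(1,1,1)$. The function $\varsigma$ is comparable to the squared distance from the orbit. The relation $\eta^2=\det\Gamma$ reads
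\[
\varsigma^2=3\eta^2+6|s^\perp|^2+6s_1s_2s_3 .
\]
On the slice $z=1$, the pair $(s^\perp,\eta)$ is a linear function of $x$ to leading order. By the implicit function theorem, $\varsigma$ is a smooth function of the polar coordinates $(r,x/r)$, and $\varsigma=R(x)+O(r^2)$ for a Euclidean norm $R$.

In a basis whose third vector is proportional to $(1,1,1)$, the $33$ entry of $3-\Gamma$ is a positive multiple of $\varsigma$. The $a3$ entries are $O(r)$, and the $ab$ block is a positive definite constant plus $O(r)$. Inverting, we find
\[
V_0^{ab}=G^{ab}+O(r),\qquad V_0^{a3}=O(1),\qquad V_0^{33}=\kappa/R+O(1)
\]
with $\kappa>0$. The estimates in the proof of Lemma \ref{lem:orders} and the equation $E^{33}=0$ force $\Delta_G(1/R)=0$. Hence $\kappa/R=H$ for some $q>0$, and $V_0$ is admissible.

The four charges span $\R^3$, and their sum is zero because $F$ is closed. After relabelling them, an orientation-preserving change of basis of the Lie algebra takes them to $u_1,\dots,u_4$.
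\end{proof}

Now mark the further rays $\ell_5,\dots,\ell_n$ through the points $(w_p,0)$, and give them charge zero. Since $V_0$ is smooth there, it is admissible for all $n$ rays. Let
\[
L\colon(S^2\R^2)^n\oplus\cX\longrightarrow\cY
\]
be the derivative of $E$ at $V_0$ with respect to $(G_1,\dots,G_n,U)$, the charges being held fixed.

\subsection{Invertibility}

\begin{theorem}\label{thm:iso}
The operator $L$ is an isomorphism.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:orders}(2) and \ref{lem:index}, the restriction of $L$ to $\cX$ is Fredholm of index $-3n$. So $L$ has index zero, and it suffices to prove injectivity. Let $W$ be the variation of $V$ given by an element of the kernel. It is smooth on $B$.

\emph{Step 1: $W$ is divergence-free.} Since $V_0$ is divergence-free, the linearisation of Lemma \ref{lem:identity} is $J(\dot D^i)=-d\dot F^i$, with $J$ formed from $V_0$. The charges are fixed, so the limiting fluxes of $\dot F$ vanish. By Lemma \ref{lem:div}, $\dot D=0$. Hence $\dot F$ is closed and has zero periods.

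\emph{Step 2: $W$ defines a deformation of the cone.} All components of $\dot F$ are $O(r^{-2})$. Write $Z\lrcorner\dot F=d\psi$, where $\psi$ has weight zero and $|\psi|\leq Cr^{-1}$. The form $\dot F+d\psi\wedge d\log\tau$ is pulled back from the punctured sphere $\Sph$. There it is exact and $O(r^{-2})$. Radial integration from a fixed small sphere around each puncture shows that it has a primitive bounded by $Cr^{-1}|\log r|$. Thus $\dot F=d\dot\theta$ for a dilation-invariant $\dot\theta$ with the same bound.

Let $\dot\varphi$ be the variation of \eqref{eq:phi} in the direction $(W,\dot\theta)$. It is a $T_0$-invariant $3$-form of weight $3$, defined on the part of $C(M_0)$ over $B$. By Proposition \ref{prop:MS} it solves the linearised torsion-free equations. The matrix $V_0^{-1/2}WV_0^{-1/2}$ is $O(r^{-3\delta})$, so
\[
|\dot\varphi|\leq Cr^{-1}|\log r| .
\]
Over a bounded range of $t$, the hypersurface $\{r=\rho\}$ in $C(M_0)$ has volume $O(\rho^{3/2})$ near $\ell_1,\dots,\ell_4$. Near the other rays, where the action is free, it has volume $O(\rho^2)$. So $\dot\varphi$ is locally integrable and the boundary terms on these hypersurfaces tend to zero. Therefore $\dot\varphi$ solves the linearised equations weakly on all of $C(M_0)$.

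By construction, the right-hand sides of the first two equations in \eqref{eq:moment} do not vary along $\dot\varphi$. The inverse of the matrix $g(\xi_i,\xi_j)$ varies by $W$.

\emph{Step 3: the deformation is trivial.} Convolve $\dot\varphi$ with an approximate identity of smooth class functions on $\SU(2)^3$. This gives smooth $T_0$-invariant solutions $\dot\varphi_N$ of weight $3$, converging to $\dot\varphi$ in $L^1_{\rm loc}$. By Proposition \ref{prop:rigid}, $\dot\varphi_N=\Lie_{Y_N}\varphi$. By averaging we may take $Y_N$ to be $T_0$-invariant. Applying $\Lie_{Y_N}$ to \eqref{eq:moment} gives
\[
d(Y_N\nu^i)=\tfrac12\varepsilon^{ijk}\dot\varphi_N(\xi_j,\xi_k,\cdot).
\]
The right-hand side has weight $3$, and $Y_N\nu^i$ tends to zero at the vertex. So $Y_N\nu^i$ is one third of the contraction of the right-hand side with $t\partial_t$, and it tends to zero in $L^1_{\rm loc}$ as $N\to\infty$. In the same way $Y_N\mu\to0$.

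The variation of the inverse of $g(\xi_i,\xi_j)$ along $\dot\varphi_N$ is
\[
Y_N(V_0)=(Y_N\nu^i)\,\partial_iV_0+(Y_N\mu)\,\partial_\mu V_0 .
\]
Over compact subsets of $B$ this converges in $L^1$ both to $W$ and to $0$. Hence $W=0$.
\end{proof}

\section{Existence of toric \gtwo{} cones}\label{sec:exist}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $p\leq4$ choose $g_p(\epsilon)\in\SL(3,\R)$, smooth in $\epsilon$, with $g_p(\epsilon)\mathbf e_3=u_p+\epsilon w_p$, and put $q_p=1$. For $p\geq5$ choose a fixed $g_p$ with $g_p\mathbf e_3=w_p$, and put $q_p=\epsilon$. The charges are then the vectors $v_p$ of the theorem, and their sum is zero.

\emph{Solving the equation.} The first four rays move with $\epsilon$, so we transport the problem to fixed rays. Let $h_p=g_p(\epsilon)g_p(0)^{-1}$. Choose a smooth family of diffeomorphisms of $\R^4\setminus0$ that commute with the dilations and equal $(\nu,\mu)\mapsto(h_p\nu,\mu)$ near the $p$th ray. Choose also a smooth family of invertible matrix functions of weight zero that equal $h_p$ near the $p$th ray. Both families should be the identity at $\epsilon=0$. We use them to pull back $V$ and $E(V)$. By $\SL(3,\R)$-equivariance, the transported operator is the original one near the rays. Elsewhere its coefficients depend smoothly on $\epsilon$.

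By Lemma \ref{lem:orders} we obtain a smooth map $(\epsilon,G_1,\dots,G_n,U)\mapsto E(V)\in\cY$ between open sets of fixed Banach spaces. It vanishes at $\epsilon=0$, $V=V_0$. Its derivative there in $(G_1,\dots,G_n,U)$ is $L$. By Theorem \ref{thm:iso} and the implicit function theorem, for small $\epsilon$ there is an admissible solution $V_\epsilon$ whose data $(G_p,U)$ differ from those of $V_0$ by $O(\epsilon)$.

\emph{Positivity.} Let $\epsilon>0$. Near each ray the block $V_\epsilon^{ab}$ is uniformly positive. So it suffices to consider the Schur complement
\[
S_\epsilon=V_\epsilon^{33}-V_\epsilon^{3a}\,(V_\epsilon^{ab})^{-1}\,V_\epsilon^{b3}.
\]
For constants $c,C>0$ independent of $\epsilon$,
\[
S_\epsilon\geq\frac cr-Cr^{-3\delta}\quad(p\leq4),\qquad
S_\epsilon\geq S_0+\epsilon\Bigl(\frac cr-Cr^{-3\delta}\Bigr)\quad(p\geq5).
\]
Hence $V_\epsilon>0$ for $r\leq r_0$, where $r_0$ is independent of $\epsilon$. On the remaining compact part of $\Sph$ we have $V_\epsilon\to V_0$ uniformly. So $V_\epsilon>0$ on $B$ for small $\epsilon$. Proposition \ref{prop:build} now gives $M$ with properties (1) and (2).

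\emph{The volume bound.} Fix a closed ball in $\R^4\setminus0$ that is disjoint from the rays at $\epsilon=0$. On it $V_\epsilon^{\pm1}$ are uniformly bounded. The projection to $\R^4$ is a Riemannian submersion for the base metric $A_{ij}d\nu^id\nu^j+\det V\,d\mu^2$. So the preimage of our ball contains a compact metric ball of a radius $\rho>0$ that is independent of $\epsilon$ and $\Lambda$. The volume form is $\pm\det V\,d\mu\wedge d\nu^{123}\wedge\theta^{123}$, so the preimage has volume at most $C\covol(\Lambda)$. On the other hand, the Bishop--Gromov inequality on $M$ shows that a compact ball of radius $\rho$ in $C(M)$ has volume at least $c\rho^7\Vol(M)$, for a universal $c>0$. This proves (3).
\end{proof}

\section{Examples and their topology}\label{sec:examples}

We first determine the diffeomorphism types, and then choose explicit vectors. The following lemma is a special case of the classification in \cite{McG}. We include a proof based on Wall's theorem.

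\begin{lemma}\label{lem:top}
Let $M$ be a closed simply connected nearly K\"ahler $6$-manifold with an effective action of a $3$-torus $T$ by automorphisms. Then the number $n$ of non-free orbits is finite, $n\geq4$, and $M$ is diffeomorphic to $X_{n-4}$.
\end{lemma}

\begin{proof}
A non-trivial isotropy group is a subgroup of $\SU(3)$ that fixes the tangent space of the orbit. It has dimension at most $2$, so the orbit has positive dimension, and the group lies in $\SU(2)$. Its fixed subspace is then a complex line, so the orbit has dimension at most $2$. It follows that the group is a maximal circle in $\SU(2)$ and that the orbit is a $2$-torus. This circle acts freely on the normal $3$-sphere. So there are finitely many non-free orbits $O_1,\dots,O_n$, and $M/T$ is a closed simply connected $3$-manifold.

The complement $P$ of the $O_p$ is a principal $T$-bundle over a manifold $Q$. Since the $O_p$ have codimension four, $P$ is simply connected and $H_2(P)=H_2(M)$. Write $\Lambda=\pi_1(T)$. The Chern class $c\colon H_2(Q)\to\Lambda$ is surjective. In particular $n>0$, and $Q$ is homotopy equivalent to a wedge of $n-1$ two-spheres. Hence $n\geq4$.

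In the homology spectral sequence of $P\to Q$, the differential $H_2(Q)\otimes\Lambda\to\bigwedge^2\Lambda$ is the exterior product with $c$, and so it is surjective too. Therefore $H_2(P)$ maps isomorphically onto the direct summand $\ker c\cong\Z^{n-4}$ of $H_2(Q)$. It follows that the homology of $M$ is torsion-free and that $b_2=n-4$. Since $\chi(M)=0$, we get $b_3=2(n-3)$.

Each $O_p$ is homologous to a torus inside a free orbit. Such a torus maps to zero in $H_2(Q)$, so $O_p$ is null-homologous. The kernel of $H^4(M)\to H^4(P)$ is generated by the Poincar\'e duals of the $O_p$, so this map is injective. Every class in $H^2(P)$ comes from $Q$, so products of such classes vanish. Moreover $TP$ is trivial. Hence the cubic form on $H^2(M)$ and the classes $p_1(M)$ and $w_2(M)$ all vanish.

By Wall \cite{Wall}, a closed simply connected spin $6$-manifold with torsion-free homology is determined up to diffeomorphism by $H^2$, its cubic form, $p_1$ and $b_3$. These invariants agree with those of $X_{n-4}$.
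\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:types}]
Lemma \ref{lem:top} shows that only the $X_m$ can occur, and $X_0=S^3\times S^3$ does occur. Let $m\geq1$ and $n=m+4$. Take
\begin{gather*}
u_1=\mathbf e_1,\quad u_2=\mathbf e_2,\quad u_3=\mathbf e_3,\quad u_4=-(1,1,1),\\
w_1=\mathbf e_2,\quad w_2=\mathbf e_3,\quad w_3=\mathbf e_1,\quad w_5=(1,0,1),\quad w_p=(1,1,p)\ \ (6\leq p\leq n),
\end{gather*}
and $w_4=-\sum_{p\neq4}w_p$. These vectors satisfy the hypotheses of Theorem \ref{thm:main}.

Put $\epsilon=1/N$ for a large integer $N$. The vectors $Nv_p$ lie in $\Z^3$. For $p\neq4$ the vector $Nv_p$ has an entry equal to $1$, and the first two entries of $Nv_4$ differ by $1$. So every $v_p$ is primitive in $\frac1N\Z^3$, and hence also in the sublattice $\Lambda=\sum\Z v_p$.

Theorem \ref{thm:main} gives a closed simply connected nearly K\"ahler manifold $M_N$ with $n$ non-free orbits. By Lemma \ref{lem:top} it is diffeomorphic to $X_m$. Finally,
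\[
\Vol(M_N)\leq C\covol(\Lambda)\leq C\,|\det(v_1,v_2,v_5)|=O(1/N).\qedhere
\]
\end{proof}

\appendix

\section{Analysis on punctured balls}\label{app}

We record the standard facts used above; see \cite{LM,Bart} for the general theory. Fix $\alpha\in(0,1)$. A function $u$ on a punctured ball in $\R^3$ belongs to $C^{l,\alpha}_s$ if the functions $\rho^{-s}u(\rho\,\cdot)$ are bounded in $C^{l,\alpha}$ on a fixed annulus, uniformly for small $\rho$.

\begin{lemma}\label{lem:newton}
Let $f\in C^{l,\alpha}_{s-2}$. The Newtonian potential of $f$ lies in $C^{l+2,\alpha}_s$ if $-1<s<0$, and in $\R\oplus C^{l+2,\alpha}_s$ if $0<s<1$. A harmonic function on the punctured ball that is $o(r^{-2})$ is the sum of a multiple of $1/r$ and a smooth function.
\end{lemma}

The first assertion follows by estimating the integral directly and applying Schauder estimates on annuli. The second follows by expanding in spherical harmonics.

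\begin{lemma}\label{lem:index}
Let $P\colon\cX\to\cY$ be a second-order operator on the punctured sphere $\Sph$, with smooth coefficients and positive scalar principal symbol. Suppose that near each puncture $r^{-\delta}(P-\Delta_G)$ is bounded from $\cX$ to $\cY$. Then $P$ is Fredholm of index $-3n$.
\end{lemma}

\begin{proof}
None of the orders that define $\cX$ is an integer, so none is an indicial root of the flat Laplacian. On a small ball around a puncture, $P$ is a small perturbation of $\Delta_G$ acting entrywise. Patching the local inverses of Lemma \ref{lem:newton} with an interior parametrix shows that $P$ is Fredholm.

The operators that satisfy the hypotheses form a convex set, so they all have the same index. One of them is $\Delta'-1$, where $\Delta'=\operatorname{div}\operatorname{grad}$ acts entrywise and comes from a smooth metric on $\Sph$ for which $\Delta'=\Delta_G$ near each puncture. All orders in $\cX$ exceed $-1$, and the elements of $\cY$ are integrable. So $\Delta'-1$ can be inverted by its Green's function on the closed sphere. By Lemma \ref{lem:newton}, it is an isomorphism onto $\cY$ from the space obtained by adjoining to $\cX$ a cut-off constant $ab$ block at each puncture. This adds $3n$ dimensions.
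\end{proof}

\end{document}
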